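\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Extended Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}

\title{Counting Rational Points on Non-split Cayley Cubic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every cubic surface over $\Q$ with four nodes on which Galois acts as $A_4$ or $S_4$, we prove the Manin--Peyre conjecture outside an explicit thin set. The thin set is Zariski dense and contains a positive proportion of the rational points, so Peyre's constant is not attained on any Zariski open subset. These surfaces contain no line or conic over $\Q$. We count half of the main term in a plane, and the other half on the quadratic twists of a double cover.
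\end{abstract}

\maketitle

\section{Introduction}

In~\cite{HB03}, Heath-Brown counts rational points on Cayley's cubic surface
\begin{equation}\label{eq:cayley}
  x_1x_2x_3+x_0x_2x_3+x_0x_1x_3+x_0x_1x_2=0.
\end{equation}
This surface has four nodes and nine lines, all defined over $\Q$. He shows that the number $N(B)$ of points off the lines with height at most $B$ satisfies
\[
  N(B)\asymp B(\log B)^6,
\]
which is the order predicted by Manin's conjecture~\cite{FMT89}. Zhao~\cite{Zhao26} has recently sharpened this to an asymptotic formula with the constant conjectured by Peyre~\cite{Peyre95}. Earlier asymptotics for non-toric cubic surfaces concern worse singularities, such as $E_6$~\cite{BBD07} and $D_4$~\cite{LB14}.

Every cubic surface with exactly four singular points becomes~\eqref{eq:cayley} over $\overline\Q$ (see~\cite{BW79}), but the other forms over $\Q$ can behave differently. The surface has a double cover by a sextic del Pezzo surface, branched only at the nodes. Gao~\cite{Gao24} uses covers of this kind to construct singular del Pezzo surfaces whose exceptional set in Manin's conjecture is Zariski dense. His cubic example is a form of~\eqref{eq:cayley} of Picard rank $4$.

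The refined conjecture~\cite{Peyre03,LST22} predicts that Peyre's formula is restored once a thin set is deleted. Browning and Heath-Brown~\cite{BHB20} prove such a statement for a quadric bundle of dimension $5$. We know of no surface for which a Zariski dense set has to be deleted and the refined conjecture has been proved.

Here we settle the conjecture for the generic form of~\eqref{eq:cayley}. Let $S\subset\PP^3$ be a cubic surface over $\Q$ with four nodes, and suppose that Galois permutes them as $A_4$ or $S_4$. Equivalently, the minimal resolution $\widetilde S$ has Picard rank $2$. Let $E$ be the quartic field of definition of a node, and $D$ its discriminant. Four conjugate vectors representing the nodes identify $\PP^3$ with $\PP(E)$. The equation of $S$ is then $\Nm(x)\Tr(a/x)=0$ for some $a\in E^\times$, and on replacing $x$ by $ax$ we have
\[
  S=\{x\in\PP(E):\Nm(x)\Tr(x^{-1})=0\}.
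\]
This is~\eqref{eq:cayley} in the conjugates $x_0,\dots,x_3$ of $x$. Define the thin set
\[
  \cT=\{x\in S(\Q): D\Nm(x)\text{ is a square}\}.
\]

We allow any height $H(x)=\prod_v\|x\|_v$, where $\|\cdot\|_v$ is positive, continuous and homogeneous of degree one on $\Q_v^4\setminus\{0\}$, and is the maximum norm for almost all $v$. Let $\tau_v$ be the volume of $S(\Q_v)$ for Peyre's local measure, which we recall in \S\ref{ssec:measures}. Let $\tau_v(d)$ be the volume of the subset on which $D\Nm(x)\in d\,\Q_v^{\times2}$. Write $C$ for the cubic resolvent field of $E$, and $F$ for the sextic field of definition of a pair of nodes. For a number field $k$, let $\rho_k$ be the residue of $\zeta_k(s)$ at $s=1$, let $\zeta_{k,p}$ be the value at $s=1$ of its Euler factor at $p$, and put $\zeta_{k,\infty}=1$. The Tamagawa volume of $\widetilde S$ is
\[
  \tau=\rho_F\,\tau_\infty\prod_p\Big(1-\frac1p\Big)\frac{\tau_p}{\zeta_{F,p}}.
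\]

\begin{theorem}\label{thm:main}
  Let $S$ and $H$ be as above. As $B\to\infty$,
  \[
    \#\{x\in S(\Q)\setminus\cT: H(x)\le B\}\sim\tfrac23\,\tau\,B\log B,
  \]
  and $\frac23\tau$ is Peyre's constant for $\widetilde S$. Moreover,
  \[
    \#\{x\in\cT:H(x)\le B\}\sim c_\cT\,B\log B,
  \]
  in which
  \[
    c_\cT=\frac{\rho_C}{6}\cdot2\tau_\infty(1)\prod_p\Big(1-\frac1p\Big)\frac{2\tau_p(1)}{\zeta_{C,p}}>0.
  \]
\end{theorem}

It follows that no closed exceptional set will serve.

\begin{corollary}\label{cor:open}
  For every non-empty Zariski open subset $U\subset S$,
  \[
    \#\{x\in U(\Q):H(x)\le B\}\sim\big(\tfrac23\tau+c_\cT\big)B\log B.
  \]
\end{corollary}

The arguments of Heath-Brown and Zhao use an integer variable for each node and each line, and single out some of these variables. That is not possible on $S$, where every curve defined over $\Q$ has degree divisible by $3$. What survives are two Galois-invariant quantities $Y(x)$ and $Z(x)$, analogous to the products $\prod y_i$ and $\prod z_{ij}$ of the variables in~\cite{HB03}. They satisfy
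\[
  Y(x)^{3/2}Z(x)\asymp H(x)^2.
\]
When $Z<B$ we count in lattices of rank $3$. This corresponds to the range in which Zhao uses Poisson summation. When $Z>B$, and so $Y\ll B^{2/3}$, we lift each point to a quadratic twist of the double cover and count in $\mathcal O_C$-lattices of rank $2$, averaged over an idele class group. In each range the difficulty is to show that few lattices have an unusually short vector. Such a vector gives a rational point of small height on $S$, and we bound these points using the other range.

\begin{remarks}\
\begin{enumerate}
  \item The set $\cT$ is the image of the rational points of a torus, compactified by a sextic del Pezzo surface. For a toric height its asymptotic is a case of the theorem of Batyrev and Tschinkel~\cite{BT98}, and the observation that such covers can accumulate is Gao's. The new content of Theorem~\ref{thm:main} is the count outside $\cT$. It requires all twists of discriminant up to about $B^{2/3}$ at once.
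  \item For a single twist, our parametrization is the universal torsor of a toric surface, and we compute densities on it in the manner of Salberger~\cite{Sal98}. Apart from classical results, the proof uses the quadratic large sieve of Heath-Brown~\cite{HB95} and the uniform geometric sieve of Browning and Heath-Brown~\cite{BHB21}.
  \item We do not obtain a power saving, and we do not treat the smaller Galois groups, for which the Picard rank exceeds $2$.
\end{enumerate}
\end{remarks}

\section*{Outline of Paper}

Section~\ref{sec:param} describes the two parametrizations of $S(\Q)$ and their local densities. Section~\ref{sec:lattices} turns points on the double covers into lattice points and records the counting lemmas.

Section~\ref{sec:upper} proves upper bounds in dyadic ranges of $Y$ and $Z$ which lose only a power of $\log\log B$. Section~\ref{sec:asymptotics} obtains an asymptotic formula in each of the two ranges, and Section~\ref{sec:sharp} combines them to prove Theorem~\ref{thm:main}.

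Two computations are postponed. Appendix~\ref{app:local} gives local normal forms on the double covers, and Appendix~\ref{app:constants} sums the leading constants of the twists.

\section{Expressing \texorpdfstring{$S(\Q)$}{S(Q)} through two parametrizations}\label{sec:param}

Fix an embedding $\overline\Q\subset\overline\Q_v$ for each place $v$ of $\Q$. A subscript $v$ on an algebra denotes its tensor product with $\Q_v$. For an element $a$ of an \'etale $\Q_v$-algebra, $|a|_v$ is the largest absolute value of its conjugates. Put $\varpi_p=p$ and $\varpi_\infty=2$. An index $k\in\{0,1,2,3\}$, or a pair of indices, is \emph{rational at $v$} if it is stable under $\mathrm{Gal}(\overline\Q_v/\Q_v)$. The conjugates $a_1,a_2,a_3$ of $a\in C$ are numbered so that $a_i$ corresponds to the partition of $\{0,1,2,3\}$ into $\{0,i\}$ and its complement.

Let $E^0$ be the trace zero subspace of $E$. Galois is transitive on pairs, so
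\begin{equation}\label{eq:nonzero}
  t_k+t_l\ne0\qquad(t\in E^0\setminus\{0\},\ k\ne l).
\end{equation}
Fix a non-zero algebraic integer $\theta\in E^0$ and put $\vartheta_i=\theta_0+\theta_i$. The numbers $c_i=\vartheta_i^2$ are the conjugates of an element $c\in C$, and $\vartheta=\vartheta_1\vartheta_2\vartheta_3$ is a non-zero integer. In $C\otimes\overline\Q=\overline\Q^3$ define
\begin{align*}
  s^{(0)}&=(\vartheta_1,\vartheta_2,\vartheta_3),& s^{(1)}&=(\vartheta_1,-\vartheta_2,-\vartheta_3),\\
  s^{(2)}&=(-\vartheta_1,\vartheta_2,-\vartheta_3),& s^{(3)}&=(-\vartheta_1,-\vartheta_2,\vartheta_3).
\end{align*}
These are square roots of $c$, and Galois permutes them as it permutes the indices $k$.

Let $\Sigma$ consist of $\infty$, the primes dividing $6D\vartheta$, and the primes at which $\|\cdot\|_p\ne|\cdot|_p$. Other primes are \emph{good}. Implied constants may depend on $S$, $H$ and any fixed weight functions. In local estimates, $f\lesssim g$ means that $f\le c_vg$ with $c_v=1$ at good primes, and $f\approx g$ means $f\lesssim g\lesssim f$.

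The letter $d$ denotes a squarefree integer, $\chi_d$ the associated primitive quadratic character (trivial if $d=1$), and $q$ the product of the good primes dividing $d$. Let $\nu(p)$ be the number of indices rational at $p$, and extend $\nu$ multiplicatively to such $q$.

\subsection{The plane}

Let $S^\circ\subset S$ be the open set where $\Nm(x)\Tr(x)\neq0$. It is the complement of the nine lines. For $t\in E^0$ put $t^\#=\Nm(t)/t$, a cubic polynomial in $t$, and note that
\[
  \Tr(t^\#)=(t_0+t_1)(t_0+t_2)(t_0+t_3).
\]
The map $t\mapsto t^\#$ identifies $\widetilde S$ with the blow-up of $\PP(E^0)$ in the six points $t_k=t_l=0$. By~\eqref{eq:nonzero}, it is a bijection from $\PP(E^0)(\Q)$ onto $S(\Q)=S^\circ(\Q)$.

For $x\in S^\circ(\Q_v)$, let $T_1\ge T_2\ge T_3\ge T_4$ be the absolute values of the conjugates of $t=1/x$. Since $\Tr t=0$, we have $T_1\approx T_2$. Define
\[
  z_v(x)=T_2/T_3,\qquad y_v(x)=T_3/T_4.
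\]
For $x\in S(\Q)$ put
\[
  Z(x)=\prod_vz_v,\quad z_\Sigma(x)=\prod_{v\in\Sigma}z_v,\quad Y(x)=\prod_vy_v,\quad H_0(x)=\prod_v|t|_v.
\]
Let $d(x)$ be the squarefree part of $D\Nm(x)$, and $q(x)$ its good part.

\begin{lemma}\label{lem:heights}
  On $S(\Q)$ we have
  \[
    H_0^3\asymp HZ,\qquad H_0^2Y\asymp H^2,\qquad Y^{3/2}Z\asymp H^2.
  \]
  If $p$ is good and $x\in S^\circ(\Q_p)$, then $y_p(x)$ is a power of $p$ whose exponent has the parity of $\mathrm{ord}_p\Nm(x)$. In particular $q(x)\le Y(x)$.
\end{lemma}

\begin{proof}
The products over $v$ of $T_1,T_2,T_3,T_4$ have orders $H_0$, $H_0$, $H_0/Z$ and $H_0/(YZ)$. The last also has order $1/H$, and the four multiply to $1$ by the product formula. This gives the three relations. At a good prime each $T_j$ is an integral power of $p$, and $|\Nm t|_p=T_1^2T_3^2/y_p$.
\end{proof}

\subsection{The double covers}

In this subsection the ground field $k$ is $\Q$ or $\Q_v$, and we suppress it from the notation. For $x\in E$ define the symmetric tensor
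\[
  M(x)=\sum_{j=0}^3x_j\,s^{(j)}\otimes s^{(j)}\in C\otimes C.
\]
As a $3\times3$ matrix it has entries $M_{ii}=c_i\Tr x$ and $M_{23}=\vartheta_2\vartheta_3X_1$, where $X_1=x_0+x_1-x_2-x_3$, and cyclically. Thus $M$ is an isomorphism onto the space of symmetric tensors whose diagonal is a scalar multiple of $c$. The Cauchy--Binet formula gives $\det M(x)=16\vartheta^2\Nm(x)\Tr(x^{-1})$. On $S^\circ$, with $t=1/x$, we have
\begin{equation}\label{eq:cofactor}
  M_{22}M_{33}-M_{23}^2=4c_2c_3(x_0+x_1)(x_2+x_3)=-4c_2c_3\Nm(x)(t_0+t_1)^2.
\end{equation}
Hence $M(x)$ has rank $2$ there, and the largest of its three principal $2\times2$ minors has absolute value $\approx|x|_v^2/y_v(x)$.

Let $K=k[\sqrt d]$, which is $k\times k$ if $d$ is a square, and let $A=C\otimes K$. We write $\eta\mapsto\bar\eta$ for the involution of $A$ over $C$, and $\eta_i,\bar\eta_i$ for the six conjugates of $\eta$. Put
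\[
  \cX_d(k)=\{\xi\in A:\xi\bar\xi=c\},\qquad K^1=\{b\in K:b\bar b=1\}.
\]
For $\xi\in\cX_d(k)$ define $\pi(\xi)\in E$ by $M(\pi(\xi))=\frac12(\xi\otimes\bar\xi+\bar\xi\otimes\xi)$. Then $\pi(\xi)$ has trace $1$ and lies on $S$.

\begin{lemma}\label{lem:cover}
  A point $x\in S^\circ(k)$ lies in $\pi(\cX_d(k))$ if and only if $D\Nm(x)\in d\,k^{\times2}$. Its preimage then consists of two orbits of $K^1$.
\end{lemma}

\begin{proof}
Scale $x$ to have trace $1$. Since $M(x)$ has rank $2$, we can write $M(x)=\mu(a\otimes a-\delta\,a'\otimes a')$ with $a,a'\in C$ and $\mu,\delta\in k^\times$. For any such expression, multiplying the three identities~\eqref{eq:cofactor} gives
\[
  \mu^6\delta^3\prod_{i<j}(a_ia_j'-a_ja_i')^2=64\,\vartheta^4\Nm(x)^3\Tr(t^\#)^2.
\]
The product $\prod(a_ia_j'-a_ja_i')$ is alternating, so it lies in $k\sqrt D$. Therefore $\delta\in D\Nm(x)k^{\times2}$, and the condition is necessary.

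If it holds, we may take $\delta=d$. Then $\xi_0=a+a'\sqrt d$ satisfies $\mu\xi_0\bar\xi_0=c$, so $\mu^3\Nm(\xi_0)=\vartheta^2$. Thus $\mu=b\bar b$ with $b=\vartheta/(\mu\Nm_{A/K}\xi_0)$, and $x=\pi(\xi)$ with $\xi=b\xi_0$. A quadratic form of rank $2$ determines its two linear factors up to order and scaling. So the preimage is $K^1\xi\sqcup K^1\bar\xi$.
\end{proof}

Let $R\subset A^\times$ be the torus $(C^\times\times K^\times)/\mathbb G_m$, whose group of points is $C^\times K^\times$. For $\gamma\in\cX_d(k)$, Hilbert's Theorem 90 shows that $\eta\mapsto\gamma\eta/\bar\eta$ induces a bijection
\begin{equation}\label{eq:h90}
  A^\times/R(k)\longrightarrow\cX_d(k)/K^1.
\end{equation}
Put $\Phi_\gamma(\eta)=\Nm(\eta)\,\pi(\gamma\eta/\bar\eta)$. In terms of the monomials $m_{ij}=\eta_l\bar\eta_l\eta_i^2\bar\eta_j^2$, where $\{i,j,l\}=\{1,2,3\}$, we have
\[
  \Tr\Phi_\gamma(\eta)=\Nm(\eta),\qquad M_{ij}(\Phi_\gamma(\eta))=\tfrac12(\gamma_i\bar\gamma_jm_{ij}+\gamma_j\bar\gamma_im_{ji}).
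\]
So $\Phi_\gamma$ is a polynomial map. Over $\Q_v$, define $m_v(\eta)=\max_{i\neq j}|m_{ij}|_v$. Suppose that $\gamma$ is a unit if $v$ is good, and lies in a fixed finite set if $v\in\Sigma$. Since $m_{ij}m_{ji}=\Nm(\eta)^2$, we then have
\begin{equation}\label{eq:Phi-m}
  \|\Phi_\gamma(\eta)\|_v\approx m_v(\eta).
\end{equation}

The next lemma is proved in Appendix~\ref{app:local}. We write $R_v=R(\Q_v)$.

\begin{lemma}\label{lem:local}
  Let $\eta\in A_v^\times$.
  \begin{enumerate}
    \item If $v\nmid q$, then $R_v\eta$ contains an element $\eta^*$ with $|\eta^*|_v\le1$ and $m_v(\eta^*)\approx1$.
    \item Let $r\in R_v$ and $n\ge0$. If $\eta$ and $r\eta$ both satisfy $|\cdot|_v\le1$ and $m_v\ge e^{-n}$, then $|r^{\pm1}|_v\le e^{3n}$.
    \item There is a constant $y_v^*\geq 1$, equal to $1$ at good primes, with the following property. Suppose that $x=\pi(\xi)\in S^\circ(\Q_v)$ has $y_v(x)>y_v^*$, and let $x_k$ be its largest conjugate. Then $k$ is rational at $v$, and $\xi\in K_v^1\,s^{(k)}\eta^*/\bar\eta^*$ for some $\eta^*$ with $|\eta^*-1|_v\lesssim y_v(x)^{-1/2}$ and $m_v(\eta^*)\approx1$.
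  \end{enumerate}
\end{lemma}

\subsection{Local densities}\label{ssec:measures}

On $\Tr x=1$ the equation of $S$ is $1+2X_1X_2X_3=X_1^2+X_2^2+X_3^2$. With $x$ normalized in this way, Peyre's local measure is
\[
  d\tau_v=\frac{|\omega|_v}{\|x\|_v},\qquad\omega=\frac{dX_1\wedge dX_2}{X_1X_2-X_3}.
\]
Galois preserves $\omega$ up to sign. Multiplying $\omega$ by a constant with rational square changes none of the products over all places that we use.

Let $\Omega$ be the standard form on $\PP(E^0)$ attached to a basis of $\mathcal O^0=\mathcal O_E\cap E^0$. On $\widetilde S$, both $\omega$ and $\Omega/\Tr(t^\#)$ have simple poles along the three lines in $\Tr x=0$, and no other zeros or poles. So we may also compute $\tau$ from the measures $d\tau_v'=|\Omega|_v/\|t^\#\|_v$.

Give each \'etale $\Q_v$-algebra the additive measure $d\eta$ defined by the wedge product of its conjugates. Its maximal order then has volume $|\mathrm{disc}|_p^{1/2}$, and $A(\Ad)/A$ has volume $1$. Multiplicative groups carry $d\eta/|\Nm\eta|_v$. We give $R_v$ the quotient measure multiplied by
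\[
  \zeta_{R,p}=\zeta_{C,p}\big(1-\chi_d(p)/p\big)^{-1},\qquad\zeta_{R,\infty}=1,
\]
and call the result $dr$. At a good prime, the units in $R_p$ form the group $R_p^0=\mathcal O_{C,p}^\times\mathcal O_{K,p}^\times$, which has volume $|d|_p^{1/2}$.

We next choose \emph{standard base points} $\gamma_v\in\cX_d(\Q_v)$ and weights $\Psi_v$ on $A_v$. They depend only on the isomorphism class of $K_v$.

If $v\in\Sigma$, take any one point $\gamma_v$, provided $\cX_d(\Q_v)$ is not empty. By Lemma~\ref{lem:local}(1), there is $c_0>0$ such that every orbit in $A_v^\times$ meets the compact set $\{|\eta|_v\le\frac12,\ m_v\ge c_0\}$. Take a continuous $\psi\ge0$ which is $1$ near this set and has compact support in $\{|\eta|_v\le1,\ m_v>0\}$. By Lemma~\ref{lem:local}(2), $R_v$ acts properly on $\{m_v>0\}$. Hence $\int\psi(r\eta)\,dr$ is continuous and bounded below there, and we put $\Psi_v(\eta)=\psi(\eta)/\int\psi(r\eta)\,dr$.

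If $p$ is good, let $\Psi_p$ be $|d|_p^{-1/2}$ times the indicator function of $\{|\eta|_p\le1,\ m_p(\eta)=1\}$. For $p\nmid q$, take $\gamma_p$ to be any one unit of $\cX_d(\Q_p)$. Such a unit exists because $A_p/C_p$ is unramified. Lemma~\ref{lem:local}(1),(2) now give
\begin{equation}\label{eq:unity}
  \int_{R_v}\Psi_v(r\eta)\,dr=1\qquad(\eta\in A_v^\times,\ v\nmid q).
\end{equation}

For $p\mid q$ there are $\nu(p)$ standard base points, namely the $s^{(k)}$ with $k$ rational at $p$. Here $m_p(\eta)=|\Nm\eta|_p$, so $\Psi_p$ is supported on the units. If $x=\pi(s^{(k)}\eta/\bar\eta)\in S^\circ(\Q_p)$, then
\begin{equation}\label{eq:unity-ram}
  \int_{R_p}\Psi_p(r\eta)\,dr=
  \begin{cases}1&\text{if $x_k$ is the largest conjugate of $x$},\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, a unit $\eta$ has $\eta/\bar\eta\equiv1\bmod\sqrt d$, so that $x$ reduces to the $k$-th node. The converse is Lemma~\ref{lem:local}(3), since $y_p>1$ by Lemma~\ref{lem:heights}.

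With $g=\xi/s^{(0)}$ we have $X_1=\frac12(g_2/g_3+g_3/g_2)$, and cyclically. It follows that $\pi^*\omega=\pm\,d\log(g_2/g_3)\wedge d\log(g_3/g_1)$. Up to constant factors, $g_2/g_3$ and $g_3/g_1$ form a basis for the characters of $A^\times/R$. Hence $|\pi^*\omega|_v$ is the quotient of $d\eta/|\Nm\eta|_v$ by $dr/\zeta_{R,v}$. Combining this with Lemma~\ref{lem:cover}, \eqref{eq:unity} and~\eqref{eq:unity-ram}, we find that
\begin{equation}\label{eq:density}
  \sum_{\gamma_v\text{ standard}}\int_{A_v}\frac{\Psi_v(\eta)\,d\eta}{\|\Phi_{\gamma_v}(\eta)\|_v}=\frac{2\tau_v(d)}{\zeta_{R,v}}.
\end{equation}
The common zeros of the $m_{ij}$ have codimension $2$. For $p\mid q$, the units of $A_p$ have volume $p^{-3/2}/\zeta_{C,p}$. Thus at good primes
\begin{equation}\label{eq:density-good}
  0<2\tau_p(d)=\zeta_{R,p}\big(1+O(p^{-2})\big)\quad(p\nmid q),\qquad2\tau_p(d)=\frac{\nu(p)}p\quad(p\mid q).
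\end{equation}

For $d\ne1$ and $P\geq2$, define
\[
  c_d=\frac{\rho_C}2L(1,\chi_d)\prod_v\frac{2\tau_v(d)}{\zeta_{R,v}},\qquad
  \varepsilon_P(q)=\frac1P+\sum_{p\mid q,\ p>P}\frac1p.
\]
The following averages are computed in Appendix~\ref{app:constants}.

\begin{proposition}\label{prop:constants}
  Summing over all $d\ne1$ with $q\le X$, we have
  \begin{gather*}
    \sum c_d=\frac\tau2\log X+O(1),\qquad\sum\nu(q)L(1,\chi_d)\ll X,\\
    \sum\frac{\nu(q)}qL(1,\chi_d)\,\varepsilon_P(q)\ll\frac{\log X}P+O_P(1).
  \end{gather*}
\end{proposition}

\section{Reduction to Lattice Points}\label{sec:lattices}

We use standard facts from the geometry of numbers~\cite{Cassels}. Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of a lattice with respect to a symmetric convex body. The body contains $\asymp\prod\max(1,\lambda_j^{-1})$ lattice points, and $\prod\lambda_j$ has the order of the covolume divided by the volume of the body. There is a \emph{reduced basis}, of lengths $\asymp\lambda_j$, in which points of the body have coordinates $O(\lambda_j^{-1})$.

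\subsection{Unfolding over the torus}

Fix $d$ and points $\gamma_v\in\cX_d(\Q_v)$ for all $v$. We assume that each $\gamma_v$ is standard or is one of the $s^{(k)}$, so that~\eqref{eq:Phi-m} applies. By the Hasse norm theorem there is a point $\gamma\in\cX_d(\Q)$. Choose an idele $\beta$ of $A$ with $\gamma\beta_v/\bar\beta_v=\gamma_v$ for all $v$. This is possible because Hilbert's Theorem 90 holds for units in an unramified extension.

For $\eta\in A$ and $r\in R(\Ad)$ write
\[
  \eta'=r\beta^{-1}\eta\in A(\Ad),\qquad u=|\Nm(r\beta^{-1})|_\Ad^{-1}.
\]
If $\eta$ is invertible, the rational point $x(\eta)=\pi(\gamma\eta/\bar\eta)$ equals $\pi(\gamma_v\eta_v'/\bar\eta_v')$ at every place. The product formula therefore gives
\begin{equation}\label{eq:height}
  H(x(\eta))=u\prod_v\|\Phi_{\gamma_v}(\eta_v')\|_v\asymp u\prod_vm_v(\eta_v').
\end{equation}
By Lemma~\ref{lem:cover} and~\eqref{eq:h90}, each $x\in S(\Q)$ with $d(x)=d$ arises from exactly two orbits of $R(\Q)$.

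When $d=1$ we have $A=C\times C$, and $u=u^+u^-$ factors accordingly. If an invertible $\eta$ has $|\eta'_v|_v\lesssim1$ for all $v$, the product formula shows that
\begin{equation}\label{eq:upm}
  u^\pm\gg1.
\end{equation}

\begin{lemma}\label{lem:volume}
  For $d\ne1$, the image of the measure $dr$ on $R(\Ad)/R(\Q)$ under $r\mapsto u$ is $\rho_CL(1,\chi_d)\,du/u$. For $d=1$, its image under $r\mapsto(u^+,u^-)$ is $\frac13\rho_C\,du^+du^-/(u^+u^-)$.
\end{lemma}

\begin{proof}
With our measures and the factors $\zeta_{k,p}$, the idele class group of a number field $k$ maps to $\rho_k$ times Lebesgue measure under the logarithm of the norm~\cite{Tate}. Let $d\ne1$, and let $(\alpha,\alpha')$ be these logarithms for $C$ and $K$. The ideles of $\Q$ translate by multiples of $(3,-2)$, with parameter $\alpha+\alpha'$, and $\log|\Nm r|_\Ad=2\alpha+3\alpha'$. This change of variables has determinant $1$, and $\rho_K=L(1,\chi_d)$.

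For $d=1$ the logarithms are $(\alpha,\alpha^+,\alpha^-)$, taken modulo $(3,-1,-1)$. The change of variables to $(\alpha+3\alpha^+,\alpha+3\alpha^-,-\alpha^-)$ has determinant $3$.
\end{proof}

\begin{lemma}\label{lem:box}
  Let $0<\epsilon_v\le1$, with $\epsilon_v=1$ for almost all $v$ and $\epsilon_p\in|d|_p^{1/2}p^{\Z}$ at good primes. Fix constants $c_v\geq1$, equal to $1$ at good primes. Let $\mathcal B$ be the product of the sets
  \[
    \mathcal B_v=\{\eta\in A_v:|\eta|_v\le c_v,\ |\eta-\bar\eta|_v\le c_v\epsilon_v,\ m_v(\eta)\ge1/c_v\}.
  \]
  For every $r$, the number of $\eta\in A^\times$ with $\eta'\in\mathcal B$ is $O(1+u\prod_v\epsilon_v^3)$.
\end{lemma}

\begin{proof}
The first two conditions define an $\mathcal O_C$-lattice in $A$ at the finite places, and a symmetric convex body at infinity. The ratio of volume to covolume is $\asymp u\prod\epsilon_v^3$. Suppose that two of the $\eta$ are linearly independent over $C$. Multiplying them by a basis of $\mathcal O_C$ shows that $\lambda_6\ll1$, and so the count is $O(u\prod\epsilon_v^3)$.

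Otherwise the ratio of any two of the $\eta$ lies in $C^\times$. By Lemma~\ref{lem:local}(2), after a fixed rescaling at $\Sigma$, this ratio is a unit at good primes and is bounded at the places of $\Sigma$. There are $O(1)$ such elements of $C$.
\end{proof}

\subsection{Counting in regular lattices}

For the rest of the paper $B$ is large and
\[
  \Theta=\exp\sqrt{\log B}.
\]
We call a lattice $\Lambda\subset\R^n$ \emph{regular} if $\lambda_n\le\Theta^{-1/10}$.

\begin{lemma}\label{lem:sieve}
  Let $\Lambda$ be a regular lattice of covolume $\Delta\gg1/B$, with identifications $\Lambda\otimes\Z_p\cong\Z_p^n$. Fix $P$. The following hold uniformly in $\Lambda$ as $B\to\infty$.
  \begin{enumerate}
    \item For $f$ in a fixed bounded equicontinuous family of functions with common compact support in $\R^n\times\prod_{p\le P}\Z_p^n$, we have $\Delta\sum_\Lambda f=\int f+o(1)$.
    \item Let $G$ be a tuple of polynomials of bounded degree without common factor over $\Q$, whose coefficients in a reduced basis are integers of size $B^{O(1)}$. Suppose that $G$ vanishes on a proportion $O(p^{-2})$ of $\Lambda/p\Lambda$ for $p\nmid Q$, and $O(p^{-1})$ for $p\mid Q$. Then the number of points of $\Lambda$ in a fixed bounded set at which $G\equiv0\bmod p$ for some $p>P$ is $O(\varepsilon_P(Q)/\Delta)$, with implied constant independent of $P$.
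  \end{enumerate}
\end{lemma}

\begin{proof}
For (1), approximate $f$ uniformly by functions which depend on the $p$-adic variables only modulo a fixed integer $m$. The sum over each coset of $m\Lambda$ is a Riemann sum of mesh $O(m\lambda_n)$.

For (2), the points lie in a box $|x_j|\le B_j$ in a reduced basis, where $V=\prod B_j\asymp1/\Delta$ and $\min B_j\gg\Theta^{1/10}$. Put $P_1=(\log B)^2$. For $p\le P_1$, each class modulo $p$ contains $O(V/p^n)$ points of the box. So the primes $P<p\le P_1$ contribute $O(V\varepsilon_P(Q))$.

For larger primes we use~\cite[Lemma 2.1]{BHB21}. For polynomials of bounded degree and height at most $W$, with no common factor in $\Z[x_1,\dots,x_n]$, it bounds the number of points of the box at which their values share a prime factor $p>P_1$ by
\[
  O\Big(\frac{V\log(VW)}{P_1\log P_1}+\frac{V\log(VW)}{\min B_j}\Big).
\]
In our case this is $o(V)$. The hypothesis modulo $p$ shows that the content of $G$ has only bounded prime factors, so it may be divided out first.
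\end{proof}

\section{Upper Bounds in Dyadic Ranges}\label{sec:upper}

We write $\cL(X)$ for a quantity of size $(\log\log100X)^{O(1)}$, which may change from line to line. This section proves the following bounds.

\begin{theorem}\label{thm:upper}
  Let $B,Y,Z,\kappa\ge1$.
  \begin{enumerate}
    \item The number of $x\in S(\Q)$ with $H(x)\asymp B$ and $Y(x)\asymp Y$ is
    \[
      \ll\cL(B)\,(B+Y^{3/2})\,(1+Y^{-1/3}\log2B).
    \]
    \item If $Z\le B$, the number with $H(x)\ll B$, $Z(x)\asymp Z$ and $z_\Sigma(x)\ge\kappa$ is
    \[
      \ll\kappa^{-1/2}B+\cL(B)\,B^{2/3}Z^{1/3}.
    \]
  \end{enumerate}
\end{theorem}

By Lemma~\ref{lem:heights}, a point of height $\asymp B$ has $Z(x)\le B$ or $Y(x)\ll B^{2/3}$. Summing over dyadic ranges gives the crude consequence
\begin{equation}\label{eq:crude}
  \#\{x\in S(\Q):H(x)\le B\}\ll B(\log2B)^3.
\end{equation}

\subsection{Bounds from the double covers}

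We prove part (1). We may assume that $Y\ll B^{4/3}$, and that $y_v^*\ge\varpi_v$ for $v\in\Sigma$. For a point $x$, put $j_v=\lfloor\log y_v/\log\varpi_v\rfloor$ if $y_v>y_v^*$, and $j_v=0$ otherwise. When $j_v>0$, let $k_v$ be the index of the largest conjugate of $x$ at $v$. The \emph{type} of $x$ consists of $d(x)$, the $j_v$ and the $k_v$.

Fix a type which occurs. Take $\gamma_v=s^{(k_v)}$ if $j_v>0$, and take $\gamma_v$ standard otherwise. Let $\mathcal B$ be as in Lemma~\ref{lem:box}, with $\epsilon_v=\varpi_v^{-j_v/2}$ and with $c_v$ large for $v\in\Sigma$. Lemma~\ref{lem:heights} shows that these $\epsilon_v$ are admissible, and $\prod\epsilon_v\asymp Y^{-1/2}$.

Suppose that $x(\eta)$ has this type. For each $v$, some $r_v$ makes $\eta_v'$ equal to the element $\eta^*$ of Lemma~\ref{lem:local}(1) or (3). We remain in $\mathcal B_v$ on multiplying $r_v$ by $ab$, where $a\in C_v^\times$ and $b\in K_v^\times$ satisfy $|b-\bar b|_v\le\epsilon_v$, and are units if $v$ is good, or lie in a small fixed neighbourhood of $1$ if $v\in\Sigma$.

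For $v\in\Sigma$ these $ab$ form a set of measure $\gg\epsilon_v$. At a good prime they form a subgroup of $R_p^0$, whose index is that of the unit group of a quadratic order. Its measure is $\epsilon_p$ if $j_p$ is zero or odd, and $\epsilon_p(1-\chi_d(p)/p)^{-1}$ otherwise. Consequently
\[
  \mathrm{meas}\{r\in R(\Ad):\eta'\in\mathcal B\}\gg Y^{-1/2}/\cL(B).
\]
By~\eqref{eq:height}, all these $r$ have $u\asymp B$. We sum over the $R(\Q)$-orbits of $\eta$, fold the integral onto $R(\Ad)/R(\Q)$, and apply Lemmas~\ref{lem:box} and~\ref{lem:volume} together with~\eqref{eq:upm}. The number of points of the given type is then
\begin{equation}\label{eq:per-type}
  \ll\cL(B)\,Y^{1/2}\Big(1+\frac B{Y^{3/2}}\Big)\cdot
  \begin{cases}L(1,\chi_d),&d\ne1,\\\log2B,&d=1.\end{cases}
\end{equation}

Write $\prod_v\varpi_v^{j_v}=nqf^2$, where $n$ is the contribution of $\Sigma$. Given $(j_v)_{v\in\Sigma}$, $d$ and $f$, there are $O(\nu(q)4^{\omega(f)})$ types. The sum of $n^{-1/2}$ over all $(j_v)_{v\in\Sigma}$ converges. By Proposition~\ref{prop:constants}, the sum of $L(1,\chi_d)$ over types with $d\ne1$ is therefore $\ll\sum4^{\omega(f)}Y/(nf^2)\ll Y$. There are $O(Y^{2/3})$ types with $d=1$. Inserting these counts into~\eqref{eq:per-type} proves part (1).

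\subsection{Bounds from the plane}

A \emph{datum} $\bz$ consists of integers $j_v\ge0$, almost all zero, together with a pair of indices $I_v$ rational at $v$ whenever $j_v>0$. Put $|\bz|=\prod\varpi_v^{j_v}$. A datum with $j_v=0$ on $\Sigma$ determines, and is determined by, an ideal of $F$ of norm $|\bz|$. It follows that
\begin{equation}\label{eq:data}
  \#\Big\{\bz:|\bz|\le Z,\ \prod_{v\in\Sigma}\varpi_v^{j_v}\ge\kappa\Big\}\ll\kappa^{-1/2}Z.
\end{equation}
Define a lattice and a norm by
\begin{align*}
  \Lambda_\bz&=\{t\in\mathcal O^0:|t_k|_p\le p^{-j_p}\text{ for all $p$ and all }k\in I_p\},\\
  |t|_\bz&=\max\Big(|t|_\infty,\ 2^{j_\infty}\max_{k\in I_\infty}|t_k|\Big),
\end{align*}
where $I_v$ is empty if $j_v=0$. The covolume of $\Lambda_\bz$ divided by the volume of the unit ball is $\asymp|\bz|^2$.

Let $n(\bz)$ be the number of $t\in\Lambda_\bz$ with $|t|_\bz\le|\bz|^{2/3}$. The minima for this ball satisfy $\lambda_1\lambda_2\lambda_3\asymp1$. Hence, for $\varrho\gg1$,
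\begin{equation}\label{eq:dilate}
  \lambda_3\ll n(\bz),\qquad\#\{t\in\Lambda_\bz:|t|_\bz\le\varrho|\bz|^{2/3}\}\ll\varrho^3+\varrho^2n(\bz).
\end{equation}
We use part (1) of Theorem~\ref{thm:upper} to show that $n(\bz)$ is small on average.

\begin{proposition}\label{prop:wall}
  We have $\sum_{Z\le|\bz|<2Z}n(\bz)\ll Z\cL(Z)$.
\end{proposition}

\begin{proof}
We may assume that $Z$ is large. Put $\delta=1/\log\log Z$. The vector $t=0$ contributes $O(Z)$. Any other $t$ is $mt^*$, where $m\in\Z$ and $t^*\in\mathcal O^0$ is primitive, and it represents a point $x\in S(\Q)$. Set
\[
  U=Z^{2/3}/H_0(x),\qquad V=UZ(x)/Z.
\]
Then $1\le|m|\ll U$.

We first count the data $\bz$ to which a given $t$ contributes. Let $J_v$ be the largest integer such that $p^{J_p}T_3\le1$, or $2^{J_\infty}T_3\le2Z^{2/3}$, where $T_3$ refers to $t$ at the place $v$. Then $0\le j_v\le J_v$. Since $\prod_vT_3\asymp H_0(x)/Z(x)$, we have
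\[
  \prod_v\varpi_v^{J_v-j_v}\ll V.
\]
In particular $V\gg1$. As $Z(x)\ll H_0(x)^3\ll Z^2$, only $O(\log Z)$ places have $J_v>0$. By Rankin's trick, the number of choices for $(j_v)$ is
\[
  \ll V^{1-\delta}\prod_{J_v>0}\big(1-\varpi_v^{\delta-1}\big)^{-1}
  \ll V^{1-\delta}\prod_{p\le(\log Z)^2}\big(1+O(1/p)\big)\ll V^{1-\delta}\cL(Z).
\]
At a good prime $p\nmid m$ with $j_p>0$, the pair $I_p$ is determined by $t$. So the total contribution of $x$ is
\[
  \ll\sum_{1\le m\ll U}6^{\omega(m)}V^{1-\delta}\cL(Z)\ll U^{3/2}V^{1-\delta}\cL(Z).
\]

We next count the points $x$ with $U$ and $V$ in given dyadic ranges. Lemma~\ref{lem:heights} gives
\[
  H(x)\asymp\frac Z{U^2V},\qquad Y(x)\asymp\frac{Z^{2/3}}{(UV)^2}.
\]
Thus $Y(x)^{3/2}\ll H(x)$. Since $Y(x)\geq 1$ and $Z^{-\delta/6}\log Z\ll1$, we also have
\[
  Y(x)^{-1/3}\log Z\le Y(x)^{-\delta/4}\log Z\ll(UV)^{\delta/2}.
\]
By Theorem~\ref{thm:upper}(1), there are $\ll\cL(Z)ZU^{-2}V^{-1}(UV)^{\delta/2}$ such points. They contribute $\ll\cL(Z)ZU^{-1/4}V^{-\delta/2}$. Summing over dyadic $U,V\gg1$ costs a factor $O(1/\delta)$.
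\end{proof}

To prove part (2), attach to $x$ the datum $\bz(x)$ in which $j_v=\lfloor\log z_v/\log\varpi_v\rfloor$ and $I_v$ indexes the two smallest conjugates of $t$. Then $|\bz(x)|\asymp Z(x)$. A primitive $t$ representing $x$ lies in $\Lambda_{\bz(x)}$, and
\[
  |t|_{\bz(x)}=|t|_\infty\ll H_0(x)\ll(BZ)^{1/3}.
\]
Apply~\eqref{eq:dilate} with $\varrho\asymp(B/Z)^{1/3}$. Summing the first term by~\eqref{eq:data} and the second by Proposition~\ref{prop:wall} completes the proof of Theorem~\ref{thm:upper}.

\section{Asymptotics in the Two Ranges}\label{sec:asymptotics}

Fix a continuous function $w\ge0$ with compact support in $(0,\infty)$ and $\int_0^\infty w=1$. Throughout this section $P$ is larger than every prime in $\Sigma$. We let $B\to\infty$ first and $P\to\infty$ afterwards.

\subsection{Contribution of the plane}

Let $\phi:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Write $Z_{\mathrm g}(x)=Z(x)/z_\Sigma(x)$. For $\kappa\ge1$, let $\tau^{(\kappa)}$ be obtained from $\tau$ by replacing $\prod_{v\in\Sigma}\tau_v$ with $\int\phi(z_\Sigma/\kappa)\prod_{v\in\Sigma}d\tau_v$. Then $\tau^{(\kappa)}\to\tau$ as $\kappa\to\infty$.

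\begin{proposition}\label{prop:plane}
  For fixed $\kappa$,
  \[
    \sum_{Z_{\mathrm g}(x)\le B/\Theta}\phi\Big(\frac{z_\Sigma(x)}\kappa\Big)w\Big(\frac{H(x)}B\Big)=\Big(\frac{\tau^{(\kappa)}}3+o(1)\Big)B\log B.
  \]
\end{proposition}

\begin{proof}
Sort the points by the good part $\bz$ of $\bz(x)$, so that $|\bz|=Z_{\mathrm g}(x)$. The lattice $\Lambda_\bz$ has index $|\bz|^2$ in $\mathcal O^0$, and the polynomial map $G(t)=t^\#/|\bz|$ is integral on it. For $t\in\Lambda_\bz$ and good $p$, we have $G(t)\not\equiv0\bmod p$ if and only if $T_1=T_2=1$ and $T_3=p^{-j_p}$. This says that $t$ is primitive at $p$ and has the prescribed datum there. The proportion of $\Lambda_\bz/p\Lambda_\bz$ on which this holds is
\[
  \sigma_p(\bz)=\begin{cases}1+O(p^{-2}),&j_p=0,\\(1-p^{-1})(1-p^{-2}),&j_p>0.\end{cases}
\]

On $\prod_{v\in\Sigma}E_v^0$ define
\[
  f(t)=\phi\big(z_\Sigma/\kappa\big)\,w\Big(\prod_{v\in\Sigma}\|t_v^\#\|_v\Big)\prod_{p\in\Sigma}\mathbf 1(t_p\text{ primitive}).
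\]
This is continuous with compact support, since $\|t^\#\|_v\asymp_\kappa|t|_v^3$ when $z_v\le2\kappa$. Embed $\Lambda_\bz$ in $E^0_\infty$ by $t\mapsto(B|\bz|)^{-1/3}t$, so that its covolume is $|\bz|/B$. The contribution of $\bz$ is half the sum of $f$ over those $t\in\Lambda_\bz$ for which no good prime divides $G(t)$.

If $n(\bz)\le\Theta^{1/5}$, the lattice is regular by~\eqref{eq:dilate}. The coefficients of $G$ in a reduced basis are then $O(B)$. Lemma~\ref{lem:sieve} evaluates the contribution as
\begin{equation}\label{eq:plane-main}
  \frac B{2|\bz|}\Big(\int f\cdot\prod_{p\notin\Sigma}\sigma_p(\bz)+O_\kappa\big(\varepsilon_P(|\bz|)\big)\Big).
\end{equation}
The error terms sum to $O_\kappa(P^{-1}B\log B)$. By Proposition~\ref{prop:wall}, only $O(Z\cL(B)\Theta^{-1/5})$ data with $|\bz|\asymp Z$ have $n(\bz)>\Theta^{1/5}$. By~\eqref{eq:dilate}, these contribute $O_\kappa(B\cL(B)\Theta^{-1/5})$ to the count and to the main terms alike, which is negligible.

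It remains to sum the main terms. Integration along lines through the origin gives
\[
  \int f=\frac23\prod_{p\in\Sigma}\Big(1-\frac1p\Big)\int\phi(z_\Sigma/\kappa)\prod_{v\in\Sigma}d\tau_v'.
\]
At a good prime, $p^{-j_p}\sigma_p(\bz)$ is the integral of $\|t^\#\|_p^{-1}$ over the primitive $t$ with the given local datum. These integrals sum to $(1-1/p)\tau_p'$. The series $\sum_\bz|\bz|^{-1-s}\prod_p\sigma_p(\bz)$ is $\zeta_F(1+s)$ times an Euler product which converges absolutely for $\operatorname{Re}s>-\frac12$. Therefore
\[
  \sum_{|\bz|\le X}\frac1{|\bz|}\prod_{p\notin\Sigma}\sigma_p(\bz)
  =\rho_F\prod_{p\in\Sigma}\frac1{\zeta_{F,p}}\prod_{p\notin\Sigma}\Big(1-\frac1p\Big)\frac{\tau_p'}{\zeta_{F,p}}\cdot\log X+O(1).
\]
Taking $X=B/\Theta$ and using~\eqref{eq:plane-main} proves the proposition.
\end{proof}

\subsection{Contribution of the double covers}

\begin{proposition}\label{prop:covers}
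  Put $Q_0=B^{2/3}/\Theta$. Then
  \[
    \sum_{\substack{x\notin\cT\\q(x)\le Q_0}}w\Big(\frac{H(x)}B\Big)\sim\frac\tau3B\log B,\qquad
    \sum_{x\in\cT}w\Big(\frac{H(x)}B\Big)\sim c_\cT B\log B.
  \]
  In both sums, the points with $Y(x)\ge q(x)\Theta$ contribute $o(B\log B)$.
\end{proposition}

Fix $d$ with $q\le Q_0$. If some place has no standard base point, then $d$ contributes no points, and $c_d=0$ by~\eqref{eq:density}. Otherwise there are $\nu(q)$ families $(\gamma_v)$ of standard base points. Put $\Psi=\prod_v\Psi_v$ and $h(\eta')=\prod_{v\in\Sigma}\|\Phi_{\gamma_v}(\eta_v')\|_v$. By~\eqref{eq:unity}, \eqref{eq:unity-ram} and~\eqref{eq:height},
\begin{equation}\label{eq:unfold}
  \sum_{d(x)=d}w\Big(\frac{H(x)}B\Big)=\frac12\sum_{(\gamma_v)}\int_{R(\Ad)/R(\Q)}\mathcal N(r)\,dr,
\end{equation}
where
\[
  \mathcal N(r)=\sum_{\eta\in A}\Psi(\eta')\,w\Big(\frac{u\,h(\eta')}B\Big).
\]
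Non-invertible $\eta\in A$ have $m_\infty(\eta')=0$ and so do not contribute. We compare $\mathcal N(r)$ with
\[
  \mathcal M(r)=u\int_{A(\Ad)}\Psi(\eta')\,w\Big(\frac{u\,h(\eta')}B\Big)d\eta'.
\]
Both vanish unless $u\asymp B$. Since $\Psi\ll q^{1/2}$, Lemma~\ref{lem:box} with $\epsilon_p=|q|_p^{1/2}$ gives
\begin{equation}\label{eq:trivial}
  \mathcal N(r),\ \mathcal M(r)\ll B/q.
\end{equation}
Let $\Lambda_r$ be the lattice of $\eta\in A$ with $|\eta_p'|_p\le1$ for all $p$, embedded in $A_\infty$ by $\eta\mapsto\eta_\infty'$. It is an $\mathcal O_C$-module of covolume $\Delta\asymp q^{3/2}/B\le\Theta^{-3/2}$. We treat the regular lattices, then the irregular ones, and then the main term.

\subsubsection{Regular lattices}

Define a polynomial map $G_\gamma:A\to C$ by giving its first conjugate
\[
  G_{\gamma,1}(\eta)=\frac{\gamma_2\bar\gamma_3m_{23}-\gamma_3\bar\gamma_2m_{32}}{\sqrt{dD}}
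  =\frac{\eta_1\bar\eta_1\,(\gamma_2\bar\gamma_3\eta_2^2\bar\eta_3^2-\gamma_3\bar\gamma_2\eta_3^2\bar\eta_2^2)}{\sqrt{dD}},
\]
and the others cyclically. The principal $2\times2$ minors of $M(\Phi_\gamma(\eta))$ are $-\frac14dD\,G_{\gamma,i}(\eta)^2$. So on the support of $\Psi_v$, the remark after~\eqref{eq:cofactor} gives
\begin{equation}\label{eq:y-G}
  y_v\approx|d|_v^{-1}\,|G_{\gamma_v}(\eta_v')|_v^{-2}.
\end{equation}

The conjugates of $G_\gamma$ have no common factor. The same is true of $G_{\gamma_p}$ modulo a good prime $p\nmid q$, so its zeros have density $O(p^{-2})$. For $p\mid q$, write $\eta=a+b\sqrt d$. Modulo $p$, the first conjugate of $G_{\gamma_p}$ is a unit times $a_1^2a_2a_3(a_3b_2-a_2b_3)$, so the zeros have density $O(p^{-1})$. In both cases $|G_{\gamma_p}|_p\le|d|_p^{-1/2}m_p$. Hence $m_p<1$ implies $G_{\gamma_p}\equiv0\bmod p$.

At each place we have $G_\gamma(\eta)=\Nm(\beta_v/r_v)G_{\gamma_v}(\eta_v')$. Divide $G_\gamma$ by the positive rational number having the same valuations as the idele $\Nm(\beta/r)$, and multiply by a fixed integer supported on $\Sigma$. The result $G$ has integer coefficients on $\Lambda_r$, and agrees with $G_{\gamma_p}$ up to a unit at each good prime. If $\Lambda_r$ is regular, its coefficients in a reduced basis are $O(u)$. So Lemma~\ref{lem:sieve}(2) applies to $G$.

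For $p>P$, drop the condition $m_p=1$ from $\Psi_p$. By what we have just shown, this changes $\mathcal N(r)$ and $\mathcal M(r)$ by $O(B\varepsilon_P(q)/q)$. There are finitely many possibilities for the local data at the remaining places, and $u/B$ lies in a compact set. Lemma~\ref{lem:sieve}(1) therefore gives
\begin{equation}\label{eq:regular}
  \mathcal N(r)=\mathcal M(r)+O\big(B\varepsilon_P(q)/q\big)\qquad(\Lambda_r\text{ regular}).
\end{equation}

The terms of $\mathcal N(r)$ with $Y(x(\eta))\ge q\Theta$ are also $O(B\varepsilon_P(q)/q)$ in total. To see this, we may assume that no $p>P$ divides $G(\eta)$. Then $y_p=|d|_p^{-1}$ for $p>P$ by~\eqref{eq:y-G}, so one of the remaining places has $y_v\ge\Theta^{1/P}$. By~\eqref{eq:y-G} again, this confines $\eta_v'$ to a shrinking neighbourhood of a compact null set. Such points make up a proportion $o(1)$ by Lemma~\ref{lem:sieve}(1).

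By Lemma~\ref{lem:volume} and Proposition~\ref{prop:constants}, all these errors contribute $O(P^{-1}B\log B)$ to the sum of~\eqref{eq:unfold} over $d\ne1$.

\subsubsection{Irregular lattices}

Consider the $d\ne1$ with $Q\le q<2Q$ and $q\leq Q_0$. Since $\Lambda_r$ is an $\mathcal O_C$-module, its minima satisfy $\lambda_1\asymp\lambda_3$ and $\lambda_4\asymp\lambda_6$. Thus $(\lambda_1\lambda_6)^3\asymp\Delta$. If $\Lambda_r$ is irregular, then $\lambda_1^6\ll\Delta^2\Theta^{3/5}\ll\Delta\Theta^{-1/2}$. So it contains a vector $\eta\ne0$ with $|\eta_\infty'|_\infty\le\lambda$, where $\lambda$ is chosen so that
\[
  B_1:=B\lambda^6\asymp Q^{3/2}\Theta^{-1/2}.
\]
As $A$ is a field, $\eta$ defines a point $x=x(\eta)$, and $H(x)\ll B_1$ by~\eqref{eq:height}.

We bound the measure of the $r\in R(\Ad)$ for which a given $\eta$ arises in this way. After dividing $r_\infty$ by $\lambda$, we have $|\eta_v'|_v\le1$ for all $v$ and $\prod m_v(\eta_v')\asymp H(x)/B_1$. With $s=1+1/\log B$, the measure is therefore
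\[
  \ll\frac{B_1}{H(x)}\prod_v\mathcal I_v,\qquad \mathcal I_v=\int_{R_v}\mathbf 1\big(|\eta_v'|_v\le1\big)\,m_v(\eta_v')^s\,dr.
\]
By Lemma~\ref{lem:local}(2), the part of the domain with $m_v\ge\varpi_v^{-j}$ lies in a translate of $\{|r^{\pm1}|_v\le\varpi_v^{3j}\}$. For $v\in\Sigma$ this set has measure $O((1+j)^4)$, so $\mathcal I_v\ll1$. At a good prime it consists of $O(j^4)$ cosets of $R_p^0$ when $j\ge1$, and of one coset when $j=0$. For $p\mid q$, the value $m_p=1$ occurs for only one standard base point, by~\eqref{eq:unity-ram}. Hence for every good $p$,
\[
  \sum_{\gamma_p\text{ standard}}\mathcal I_p\le|d|_p^{1/2}\big(1+O(p^{-s})\big).
\]

Each $x$ determines $d$ and arises from two orbits. Summed over $d$ and $(\gamma_v)$, the measure of the irregular $r\in R(\Ad)/R(\Q)$ with $u\asymp B$ is thus
\[
  \ll Q^{-1/2}(\log B)^{O(1)}\sum_{H(x)\ll B_1}\frac{B_1}{H(x)}\ll Q\,\Theta^{-1/2}(\log B)^{O(1)},
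\]
by~\eqref{eq:crude}. In view of~\eqref{eq:trivial}, irregular lattices contribute $o(B)$ to the integrals of $\mathcal N$ and of $\mathcal M$, even after summing over dyadic $Q$.

\subsubsection{The main term}

We have $\int_0^\infty w(uh/B)\,du=B/h$. So for $d\ne1$, Lemma~\ref{lem:volume} and~\eqref{eq:density} give
\[
  \frac12\sum_{(\gamma_v)}\int\mathcal M(r)\,dr=\frac{\rho_C}2L(1,\chi_d)\,B\prod_v\frac{2\tau_v(d)}{\zeta_{R,v}}=c_dB.
\]
By Proposition~\ref{prop:constants}, the sum over $q\le Q_0$ is asymptotic to $\frac\tau2B\log Q_0\sim\frac\tau3B\log B$.

Finally let $d=1$. Then $\Lambda_r$ is a direct sum of two $\mathcal O_C$-modules of rank one, whose minima are $\asymp(u^\pm)^{-1/3}$. It is regular when $u^+,u^-\ge\Theta$. By~\eqref{eq:upm}, \eqref{eq:trivial} and Lemma~\ref{lem:volume}, the other $r$ contribute $O(B\log\Theta)$ to~\eqref{eq:unfold}. On the set where $u^\pm\ge\Theta$ and $u\asymp B$, the image of $dr$ under $r\mapsto u$ is $\frac13\rho_C(\log B+O(\log\Theta))\,du/u$. Using~\eqref{eq:regular}, we find that~\eqref{eq:unfold} equals
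\[
  \Big(\frac{\rho_C}6\prod_v\frac{2\tau_v(1)}{\zeta_{R,v}}+O(P^{-1})\Big)B\log B,
\]
and that points with $Y\ge\Theta$ contribute $O(P^{-1}B\log B)$. The constant is $c_\cT$. It is positive by~\eqref{eq:density} and~\eqref{eq:density-good}, because $(c,1)\in\cX_1(\Q)$. Letting $P\to\infty$ proves Proposition~\ref{prop:covers}.

\section{Asymptotics for the Sharp Count}\label{sec:sharp}

\subsection*{Combining the ranges}

Fix $\kappa$, and let $x$ have height $\asymp B$. The two propositions of Section~\ref{sec:asymptotics} count $x$ with total multiplicity
\[
  \phi\big(z_\Sigma(x)/\kappa\big)\mathbf 1\big(Z_{\mathrm g}(x)\le B/\Theta\big)+\mathbf 1\big(q(x)\le Q_0\big).
\]
We show that this equals $1$ for almost all $x$.

If it exceeds $1$, then $Z(x)\le2\kappa B/\Theta$ and $q(x)\le Q_0$. For large $B$, Lemma~\ref{lem:heights} then gives $Y(x)\ge B^{2/3}\ge q(x)\Theta$. These points contribute $o(B\log B)$ by Proposition~\ref{prop:covers}.

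If it is less than $1$, then $Y(x)\ge q(x)>Q_0$, and so $Z(x)\ll B\Theta^{3/2}$. In addition, $Z(x)>B/\Theta$ or $z_\Sigma(x)>\kappa$. The range $B/\Theta<Z(x)\ll B\Theta^{3/2}$ consists of $O(\sqrt{\log B})$ dyadic ranges. Each contains $O(B\cL(B))$ points, by Theorem~\ref{thm:upper}(2) if $Z\le B$ and by Theorem~\ref{thm:upper}(1) if $Z>B$. The points with $Z(x)\le B/\Theta$ and $z_\Sigma(x)>\kappa$ number $O(\kappa^{-1/2}B\log B+B)$, by Theorem~\ref{thm:upper}(2).

We conclude that
\[
  \sum_{x\in S(\Q)\setminus\cT}w\Big(\frac{H(x)}B\Big)=\Big(\frac{\tau^{(\kappa)}}3+\frac\tau3+O(\kappa^{-1/2})+o(1)\Big)B\log B.
\]
On letting $\kappa\to\infty$, the constant becomes $\frac23\tau$. Now approximate the indicator function of $(\frac12,1]$ from above and below by multiples of admissible weights $w$, and sum over the ranges $2^{-j-1}B<H\le2^{-j}B$. Doing the same for $\cT$ gives both asymptotic formulas of Theorem~\ref{thm:main}.

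\subsection*{Peyre's constant}

Let $\ell$ be the class of a line in $\PP(E^0)$, and $e$ the sum of the six exceptional curves. The geometric Picard group of $\widetilde S$ is a permutation module with $L$-function $\zeta(s)\zeta_F(s)$. So Peyre's Tamagawa volume is $\tau$, and the cohomological factor is $1$.

The invariant part is $\Z\ell\oplus\Z e$, and $-K_{\widetilde S}=3\ell-e$. The four curves over the nodes have total class $4\ell-2e$. This divisor and $e$ can each be contracted, so they generate the effective cone. The remaining factor in Peyre's constant is therefore
\[
  \alpha(\widetilde S)=\int_0^\infty\!\!\int_0^{2a}\exp(b-3a)\,db\,da=\frac23.
\]
This completes the proof of Theorem~\ref{thm:main}.

Since $-K_{\widetilde S}\cdot\ell=3$ and $-K_{\widetilde S}\cdot e=6$, every curve on $S$ defined over $\Q$ has degree divisible by $3$. An irreducible curve with infinitely many rational points is geometrically irreducible, so it has $O(B^{2/3})$ points of height at most $B$. Corollary~\ref{cor:open} follows.

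\appendix

\section{Local Normal Forms}\label{app:local}

Here we prove Lemma~\ref{lem:local}. For $\eta\in A_v^\times$ put
\[
  \ell_i=\log|\eta_i/\bar\eta_i|_v,\qquad n_i=\max(|\eta_i|_v,|\bar\eta_i|_v).
\]
Since $m_{ij}=\Nm(\eta)\,(\eta_i/\bar\eta_i)(\bar\eta_j/\eta_j)$, we have
\begin{equation}\label{eq:median}
  m_v(\eta)=(n_1n_2n_3)^2\exp\Big(\max_i\ell_i-\min_i\ell_i-\sum_i|\ell_i|\Big).
\end{equation}
If $\ell^*$ is the median of the $\ell_i$, the exponent in~\eqref{eq:median} lies between $-3|\ell^*|$ and $-|\ell^*|$.

\begin{proof}[Proof of (1)]
If $K_v$ is a field, a Galois element acting non-trivially on it shows that the multiset of the $\ell_i$ is stable under negation. Hence $\ell^*=0$. If $K_v$ is split, multiplication by $b\in K_v^\times$ adds $\log|b/\bar b|_v$ to every $\ell_i$. We can then arrange that $\ell^*=O(1)$, and that $\ell^*=0$ if $v$ is good.

Next multiply by an element of $C_v^\times$ so that $1\lesssim n_i\le1$ for each $i$. Equality is attainable at a good prime $p\nmid q$, because $A_p$ is unramified. The claim now follows from~\eqref{eq:median}.
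\end{proof}

\begin{proof}[Proof of (2)]
By~\eqref{eq:median}, both $\eta$ and $r\eta$ have $|\ell^*|\le n$ and $e^{-n/2}\le n_i\le1$. Write $r=ab$ with $a\in C_v^\times$ and $b\in K_v^\times$. The number $\log|r_i/\bar r_i|_v$ does not depend on $i$. It is the difference of the two medians, so its absolute value is at most $2n$. The ratio $n_i(r\eta)/n_i(\eta)$ lies between $|r_i|_v$ and $|\bar r_i|_v$. Hence the logarithms of both have absolute value at most $2n+n/2$.
\end{proof}

\begin{proof}[Proof of (3)]
Put $\epsilon=y_v(x)^{-1/2}$. In this proof all implied constants are $1$ at good primes. As $y_v>1$, the largest conjugate $x_k$ is unique, so $k$ is rational at $v$ and $s^{(k)}\in C_v$. Since $\Tr x=1$, taking $y_v^*$ large for $v\in\Sigma$ ensures that $x_k=1+O(\epsilon^2)$ and that the other conjugates are $O(\epsilon^2)$.

Let $g=\xi/s^{(k)}$, so that $g\bar g=1$. Then
\[
  \frac12\Big(\frac{g_i}{g_j}+\frac{g_j}{g_i}\Big)=\frac{M_{ij}(x)}{s_i^{(k)}s_j^{(k)}}=1+O(\epsilon^2),
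\]
and therefore $g_i/g_j=1+O(\epsilon)$. Put $b_0=\Tr_{A_v/K_v}g$ and
\[
  b=\frac{b_0}{\bar b_0\Nm_{A_v/K_v}g}\in K_v^1.
\]
We have $b_0=3g_1(1+O(\epsilon))$ and $\bar b_0=3g_1^{-1}(1+O(\epsilon))$, so $bg=1+O(\epsilon)$. The element $\eta^*=\frac12(1+bg)$ satisfies $\eta^*/\bar\eta^*=bg$ and has the required size.
\end{proof}

\section{Summing the Constants \texorpdfstring{$c_d$}{cd}}\label{app:constants}

Here we prove Proposition~\ref{prop:constants}. By~\eqref{eq:density-good}, at good primes $p\nmid d$ we may write
\[
  2\tau_p(d)=a_p\Big(1+\frac{\chi_d(p)b_p}p\Big),\qquad a_p=\zeta_{C,p}\big(1+O(p^{-2})\big),\quad b_p=1+O(p^{-1}),
\]
where $a_p>0$ and $b_p$ do not depend on $d$. Adding up the four square classes of $\Q_p^\times$ gives
\begin{equation}\label{eq:tau-p}
  \tau_p=a_p+\nu(p)/p.
\end{equation}
Let $b$ be the multiplicative function supported on squarefree products of good primes with $b(p)=b_p$. Then $b=1*b'$ with $\sum|b'(n)|n^{-2/3}<\infty$. For $d\ne1$ it follows that
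\[
  \mathsf L(d):=\sum_m\frac{b(m)\chi_d(m)}m=\prod_{p\notin\Sigma}\Big(1+\frac{\chi_d(p)b_p}p\Big)\asymp L(1,\chi_d).
\]
Write $d=eq$, where $e$ is one of the $2^{|\Sigma|}$ squarefree integers of either sign supported on $\Sigma$.

\begin{lemma}\label{lem:average}
  Let $g$ be multiplicative and supported on squarefree products of good primes, with $g(p)=\nu(p)+O(1/p)$. Let $\psi$ be a character of $\prod_{p\in\Sigma}\Z_p^\times/\Z_p^{\times2}$. There is $\delta>0$ such that
  \[
    \sum_{q\le X,\ eq\ne1}g(q)\psi(q)\mathsf L(eq)=\mathbf 1_{\psi=1}\,\mathfrak S(g)X+O_g(X^{1-\delta}),
  \]
  in which $\mathfrak S(g)=\rho_E\prod_p\zeta_{E,p}^{-1}\,(1+g(p)/p)$.
\end{lemma}

\begin{proof}
Sums of $\chi_{eq}$ over intervals are $O(X)$. Hence
\[
  \sum_{m\le M}b(m)\chi_{eq}(m)\ll\sum_n|b'(n)|\min(M/n,X)\ll M^{2/3}X^{1/3},
\]
and the terms $m>X^2$ contribute $O(X^{-1/3})$ to $\mathsf L(eq)$.

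For the other terms write $\chi_{eq}(m)=(\frac em)(\frac qm)$. Heath-Brown's large sieve~\cite[Theorem 1]{HB95} states that
\[
  \sum_{m\le M}\Big|\sum_{q\le X}\alpha_q\Big(\frac qm\Big)\Big|^2\ll_\epsilon(MX)^\epsilon(M+X)\sum_{q\le X}|\alpha_q|^2,
\]
where $m$ and $q$ are odd and squarefree. By Cauchy's inequality, a dyadic range $m\asymp M\leq X^2$ contributes $O(X^\epsilon(X^{1/2}+XM^{-1/2}))$. This saves a power of $X$ when $M>X^{\delta_1}$, for any fixed $\delta_1>0$.

For $m\le X^{\delta_1}$ put $\psi'=\psi\cdot(\frac\cdot m)$. The series $\sum g(q)\psi'(q)q^{-s}$ is the Hecke $L$-function $L(s,\psi'\circ\Nm_{E/\Q})$, with its factors at $m$ and $\Sigma$ removed, times an Euler product which is uniformly bounded for $\operatorname{Re}s\ge\frac34$. The field $E$ has no quadratic subfield. So there is a pole only when $\psi=1$ and $m=1$, and its residue is $\mathfrak S(g)$. Perron's formula and the convexity bound evaluate the sum over $q$ with an error $O(m^{O(1)}X^{1-\delta_0})$ for an absolute $\delta_0>0$. Taking $\delta_1$ small proves the lemma.
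\end{proof}

The choice $g=\nu$ gives the second estimate of Proposition~\ref{prop:constants}. For the third, let $g_P(p)=\nu(p)(1+\mathbf 1_{p>P}/p)$. Then
\[
  \nu(q)\sum_{p\mid q,\ p>P}\frac1p\le g_P(q)-\nu(q),\qquad\mathfrak S(g_P)-\mathfrak S(\nu)\ll\frac1P,
\]
and the estimate follows by partial summation.

For the first, take $g(p)=\nu(p)/a_p$. By~\eqref{eq:density-good},
\[
  c_{eq}=\frac{\rho_C}2\prod_{v\in\Sigma}\frac{2\tau_v(eq)}{\zeta_{C,v}}\prod_{p\notin\Sigma}\frac{a_p}{\zeta_{C,p}}\cdot\frac{g(q)}q\,\mathsf L(eq).
\]
Expand $\prod_{v\in\Sigma}2\tau_v(eq)$, as a function of $q$, in the characters $\psi$. Only its mean value produces a main term. The group $\prod_{p\in\Sigma}\Z_p^\times/\Z_p^{\times2}$ has order $2^{|\Sigma|}$. As $q$ runs over this group and $e$ varies, $eq$ runs once over $\prod_{v\in\Sigma}\Q_v^\times/\Q_v^{\times2}$. So the mean values sum over $e$ to $\prod_{v\in\Sigma}\tau_v$. Lemma~\ref{lem:average} and~\eqref{eq:tau-p} now give
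\[
  \sum_{d\ne1,\ q\le X}c_d=\frac{\rho_C\rho_E}2\prod_v\frac{\tau_v}{\zeta_{C,v}\zeta_{E,v}}\cdot\log X+O(1).
\]
For each element of $S_4$, the numbers of fixed indices and of fixed partitions add up to one more than the number of fixed pairs. Hence $\zeta_C(s)\zeta_E(s)=\zeta(s)\zeta_F(s)$, and the constant above is $\tau/2$.

\end{document}
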